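\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\gh}{\mathfrak{g}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\con}{\leftrightarrow}
\newcommand{\ncon}{\nleftrightarrow}
\newcommand{\rf}{\mathrm{ref}}

\title{The ordered phase of the $4$-dimensional $\varphi^4$ model:\\
spontaneous magnetisation and its logarithmic correction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the critical behaviour of the weakly-coupled one-component $\vp^4$ model on $\Z^4$ as the critical point is approached from the ordered phase. At distance $t$ from the critical point, the spontaneous magnetisation is bounded above and below by multiples of $t^{1/2}|\log t|^{1/3}$. We also obtain two-sided bounds on the magnetisation in a full neighbourhood of the critical point in the temperature--field plane, and on the singular part of the energy. Existing renormalisation group results are used only at and above the critical temperature. We carry them across the transition by convexity and a new random current estimate. The estimate shows that a magnetisation $m$ raises the energy by at most a multiple of $m^2|\log t|^{-1/3}$.
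\end{abstract}

\tableofcontents

\section{Introduction and main results}

\subsection{Critical behaviour from the ordered phase}

In its upper critical dimension $d=4$, the $\vp^4$ model is predicted to follow mean-field theory up to powers of logarithms \cite{LK69,BLZ73}. For weak coupling, the rigorous renormalisation group (RG) has confirmed this on the disordered side of the transition and at the critical point. The results cover the two-point function \cite{GK85,ST16}, the susceptibility and specific heat \cite{HT87,BBS14}, the critical isotherm \cite{Loh20}, and finite-size scaling \cite{Par25}. For one component, Gaussianity of the scaling limits is known at every coupling \cite{AD21}.

Much less is known on the ordered side. At distance $t$ from the critical point, the spontaneous magnetisation is predicted to be of order
\begin{equation}\label{eq:pred}
t^{1/2}|\log t|^{1/3}.
\end{equation}
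Michta, Park and Slade \cite[Sections~1.4.1, 1.5.1]{MPS} single this out as the missing item among the rigorous results for $\Z^4$. They point out that present RG methods do not reach it, and they detect a trace of it at the low-temperature edge of the critical window of the hierarchical model. The closest earlier result is due to Aizenman and Fern\'andez \cite{AF86}, who bound the spontaneous magnetisation of the $4$-dimensional Ising model between multiples of $t^{1/2}$ and $t^{1/2}|\log t|^{3/2}$. For the $\vp^4$ model, it is known to vanish at the critical point \cite{GPPS}.

For the weakly-coupled one-component model on $\Z^4$, we prove that:
\begin{itemize}
\item The spontaneous magnetisation has the order \eqref{eq:pred}.
\item The magnetisation has its predicted order, logarithms included, throughout a neighbourhood of the critical point in the temperature--field plane.
\item The singular part of the energy has order $t|\log t|^{1/3}$ in the ordered phase, and exceeds its value in the disordered phase by an amount of that order.
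\end{itemize}
These are two-sided bounds. We do not prove that the amplitudes exist.

\medskip\noindent{\bf Notation.}
We write $f\lesssim f'$ if $f\le Cf'$ with $C$ depending only on the coupling constant $g$. We write $f\asymp f'$ if $f\lesssim f'\lesssim f$. For $x\in\Z^4$, $|x|$ is the supremum norm and $\|x\|=1\vee|x|$. Also, $\Lambda_r=\{x:|x|\le r\}$ and $\la F;F'\ra=\la FF'\ra-\la F\ra\la F'\ra$.

\subsection{The model}

Given $g>0$, $\nu\in\mathbb R$, $h\ge0$ and a finite set $\Lambda\subset\Z^4$, the model with free boundary conditions is the probability measure on $\mathbb R^\Lambda$ with density proportional to $e^{-H}$, where
\begin{equation}
H(\vp)=-\sum_{\{x,y\}\subset\Lambda,\ x\sim y}\vp_x\vp_y+\sum_{x\in\Lambda}\Big(\tfrac14g\vp_x^4+\tfrac12(\nu+8)\vp_x^2-h\vp_x\Big).
\end{equation}
The term $8$ is the diagonal part of the Laplacian. Let $\nu_c$ be the value of $\nu$ at which the zero-field susceptibility diverges. We use the parameter
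\[
t=\nu_c-\nu,
\]
so that $t>0$ is the ordered phase. Let $\la\cdot\ra_{t,h}$ be the limit as $\Lambda\uparrow\Z^4$, and let $p(t,h)$ be the pressure. The \emph{magnetisation}, \emph{energy} and \emph{two-point function} are
\begin{equation}
m(t,h)=\la\vp_0\ra_{t,h},\qquad e(t,h)=\tfrac12\la\vp_0^2\ra_{t,h},\qquad G_{t,h}(x)=\la\vp_0\vp_x\ra_{t,h}.
\end{equation}
For $t>0$, we write $m_+(t)$, $e_+(t)$ and $\chi_+(t)$ for the limits of $m$, $e$ and $\partial_hm$ as $h\downarrow0$. For $t<0$, we write $\chi(t)=\sum_xG_{t,0}(x)$.

\subsection{Main results}

In all three theorems, $g>0$ is fixed and sufficiently small.

\begin{theorem}[Spontaneous magnetisation]\label{thm:mag}
For all sufficiently small $t>0$,
\[
m_+(t)\asymp t^{1/2}|\log t|^{1/3}.
\]
\end{theorem}

\begin{theorem}[Equation of state]\label{thm:eos}
For all sufficiently small $t>0$ and $h>0$,
\begin{align*}
m(t,h)&\asymp t^{1/2}|\log t|^{1/3}+h^{1/3}|\log h|^{1/3},\\
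m(-t,h)&\asymp\min\big\{h\,t^{-1}|\log t|^{1/3},\ h^{1/3}|\log h|^{1/3}\big\}.
\end{align*}
\end{theorem}

\begin{theorem}[Energy and susceptibility]\label{thm:energy}
For all sufficiently small $t>0$,
\begin{align*}
e_+(t)-e(0,0)&\asymp t|\log t|^{1/3},\\
\big[e_+(t)-e(0,0)\big]-\big[e(0,0)-e(-t,0)\big]&\asymp t|\log t|^{1/3},
\end{align*}
and $\chi_+(t)\gtrsim t^{-1}|\log t|^{1/3}$.
\end{theorem}

The second estimate of Theorem~\ref{thm:energy} is an integrated form of the prediction that the specific heat has a strictly larger amplitude in the ordered phase.

\subsection{Discussion of main results}

Let $k=|\log t|$. Heuristically, the free energy at magnetisation $m$ has the Landau form
\[
-\tfrac12\,c\,k^{-1/3}\,t\,m^2+\tfrac14\,c'k^{-1}m^4 .
\]
Its minimiser has the order \eqref{eq:pred}. The two coefficients can be read off from the susceptibility for $t<0$ and from the isotherm at $t=0$. The difficulty is to show that the first term persists for $t>0$. This amounts to showing that a magnetisation $m$ raises the energy by about $k^{-1/3}m^2$. The classical correlation inequalities give only $m^2$.

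We prove the upper bound $k^{-1/3}m^2$ with random currents. The increase of the energy is the weight of two disjoint clusters that start at the same site and travel far. We show that their mutual avoidance costs at least as much as it does in the \emph{critical} state, where the cost is known. We need no matching lower bound from random currents. Convexity of the pressure replaces it, once the short-distance part of the specific heat has been subtracted.

The smallness of $g$ enters only through Theorem~\ref{thm:input} below. Our theorems therefore hold for every $g$ for which those four estimates are valid.

\subsection{Open problems}

\noindent{\bf Problem 1.} Prove that the ratio of $m_+(t)$ to \eqref{eq:pred} converges. Our argument loses constants in Lemma~\ref{lem:reflect} and in \eqref{eq:split}.

\smallskip\noindent{\bf Problem 2.} Prove an upper bound on $\chi_+(t)$ that matches Theorem~\ref{thm:energy}.

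\smallskip\noindent{\bf Problem 3.} Treat $n\ge2$ components, where the exponent $\frac13$ should become $\frac3{n+8}$. Our use of the switching lemma is specific to $n=1$.

\subsection{Structure of proof and guide to the paper}

Section~\ref{sec:key} states the results we take from the literature, and then our two main estimates, Theorems~\ref{thm:star} and \ref{thm:heat}. Section~\ref{sec:main} deduces Theorems~\ref{thm:mag}--\ref{thm:energy} from them by calculus. Section~\ref{sec:currents} prepares the random current estimates, and Section~\ref{sec:heat} proves Theorem~\ref{thm:heat}. Section~\ref{sec:thin} shows that a long cluster has its typical volume on most scales. Section~\ref{sec:star} uses this to prove Theorem~\ref{thm:star}.

We borrow two techniques. The first is the folding of a current across a hyperplane. It is due to Aizenman, Duminil-Copin, Tassion and Warzel \cite{ADTW19}, and was applied to the faces of a box by Duminil-Copin and Panis \cite{DP25}. The second is the relocation of sources by inserting a concentrated count of cluster points. It comes from the mixing theorem of Aizenman and Duminil-Copin \cite{AD21}. Lemmas~\ref{lem:drop} and \ref{lem:second} are variants of inequalities in the appendix of \cite{AD21}.

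\section{The energy near the critical point}\label{sec:key}

\subsection{Results from the literature}

\begin{theorem}\label{thm:input}
For sufficiently small $g>0$, all $x\in\Z^4$, and small $t,h>0$,
\begin{align}
\chi(-t)&\asymp t^{-1}|\log t|^{1/3},\label{eq:in-chi}\\
G_{0,0}(x)&\asymp\|x\|^{-2},\label{eq:in-G}\\
\la\vp_0^2;\vp_x^2\ra_{0,0}&\lesssim\|x\|^{-4}\big(\log(2+|x|)\big)^{-2/3},\label{eq:in-ee}\\
m(0,h)&\asymp h^{1/3}|\log h|^{1/3}.\label{eq:in-iso}
\end{align}
\end{theorem}

Each of these is known with an asymptotic constant. The first is proved in \cite{BBS14} (see also \cite{HT87}), and the second and third in \cite{ST16}. The fourth is Lohmann's theorem \cite{Loh20}, as recorded in \cite[Section~1.4.1]{MPS}. It is used only in Section~\ref{sec:main}. We abbreviate $G_c=G_{0,0}$.

We also use the following standard facts \cite{FFS92,SG73,LP76}.
\begin{itemize}
\item By the Griffiths inequalities, correlations are nonnegative and increase with the couplings, the field and the domain.
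\item By the GHS inequality, $m$ is concave in $h$.
\item For $h>0$, the Lee--Yang theorem implies that $p$ is differentiable in $h$. Hence $m=\partial_hp$ is continuous in $(t,h)$. Also, free and periodic boundary conditions have the same limit.
\item The pressure is the integral of $e$ with respect to $t$.
\end{itemize}

In zero field, the Gaussian inequality \cite{New75} gives, for $F=\vp_{x_1}\cdots\vp_{x_{2n}}$,
\begin{equation}\label{eq:gauss}
0\le\la F;\vp_y\vp_{y'}\ra\le\sum_{i\ne j}\la\vp_{x_i}\vp_y\ra\la\vp_{x_j}\vp_{y'}\ra\Big\la\prod_{l\ne i,j}\vp_{x_l}\Big\ra .
\end{equation}
If $h>0$, or if $h=0$ and $t\le0$, the infrared bound and the Messager--Miracle-Sol\'e (MMS) inequalities \cite{FSS76,MM77,Sok82} give
\begin{equation}\label{eq:IR}
m^2\le G_{t,h}(x)\le m^2+C\|x\|^{-2}.
\end{equation}
In the same range, for a unit vector $\mathbf e$ and for $x$ in the cone $\{2\max_{i\ge2}|x_i|\le x_1\}$ or one of its images under lattice symmetries,
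\begin{equation}\label{eq:grad}
|G_{t,h}(x+\mathbf e)-G_{t,h}(x)|\lesssim\|x\|^{-3}.
\end{equation}
Indeed, reflection positivity represents $G_{t,h}(x)-m^2$ as a matrix element of $T^{x_1}$, where $0\le T\le1$. For $\mathbf e=\pm\mathbf e_1$, \eqref{eq:grad} then follows from $T^{2n}(1-T)\le n^{-1}T^{n}$, the Cauchy--Schwarz inequality and \eqref{eq:IR}. For other $\mathbf e$, the diagonal MMS inequalities place $G_{t,h}(x+\mathbf e)$ between $G_{t,h}(x+\mathbf e_1)$ and $G_{t,h}(x-\mathbf e_1)$.

\subsection{The reference model}

From now on, $\eps>0$ is small, $|t|\le\eps$, and
\begin{equation}
k=\log\eps^{-1},\qquad R=\lfloor\eps^{-1/2}k^{-1/12}\rfloor,\qquad\tau=R^{-2}\ge\eps .
\end{equation}
The \emph{reference model} is the zero-field model with parameter $t$ at the sites of $\Lambda_{2R}$ and parameter $-\tau$ elsewhere. We write $G^\rf(x,y)$ for its two-point function and $e^\rf(t)$ for its energy at the origin. For a box $B\subset\Lambda_{2R}$, we write $\la\cdot\ra_B$ and $G_B(x,y)$ for the zero-field model on $B$ with parameter $t$ and free boundary conditions.

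\begin{lemma}\label{lem:ref}
For $x,y\in B\subset\Lambda_{2R}$, we have $G_B(x,y)\le G^\rf(x,y)\lesssim\|x-y\|^{-2}$. If $B\supset\Lambda_{R/2}$, and $F$ is a product of two or four spins in $\Lambda_{R/10}$, then
\begin{equation}\label{eq:local}
\la F\ra_B=\la F\ra_{0,0}+O(R^{-1}).
\end{equation}
\end{lemma}

\begin{proof}
For $t\le0$, the Griffiths inequalities give $G^\rf(x,y)\le C_0\|x-y\|^{-2}$. For $t>0$, \eqref{eq:gauss} gives
\[
\partial_tG^\rf(x,y)\le\sum_{w\in\Lambda_{2R}}G^\rf(x,w)G^\rf(w,y).
\]
As long as the bound holds on $\Lambda_{2R}$ with $2C_0$ in place of $C_0$, the right-hand side is $O(R^2\|x-y\|^{-2})$. Since $\eps R^2\to0$, a continuity argument in finite volume extends the bound up to $t=\eps$.

For \eqref{eq:local}, we use \eqref{eq:gauss} twice. Moving $t$ to $0$ changes $\la F\ra_B$ by $O(\eps k)$. Switching on the edges that leave $B$ then changes it by $O(R^3R^{-4})$.
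\end{proof}

\subsection{The two main estimates}

We call $(t,h)$ \emph{admissible} if
\[
|t|\le\eps,\qquad0<h\le k^{1/6}\eps^{3/2},\qquad m=m(t,h)\le k\eps^{1/2}.
\]
For admissible $(t,h)$, we set $\Gamma=m^2+R^{-2}$. Then
\begin{equation}\label{eq:Gamma}
\Gamma\le2k^2R^{-2},\qquad hR^2\le\Gamma^{1/2},\qquad G_{t,h}(x)\lesssim\Gamma\quad(|x|\gtrsim R).
\end{equation}

\begin{theorem}[Energy due to a magnetisation]\label{thm:star}
There is a constant $\kappa$ such that, for small $\eps$ and admissible $(t,h)$,
\[
0\le e(t,h)-e^\rf(t)\le\kappa k^{-1/3}\Gamma+\kappa\,hmR^2 .
\]
\end{theorem}

\begin{theorem}[Short-distance specific heat]\label{thm:heat}
For small $\eps$, there is a number $c_*=c_*(\eps)$ with $0\le c_*\lesssim k^{1/3}$ such that
\[
|\partial_te^\rf(t)-c_*|\lesssim\log k\qquad(|t|\le\eps).
\]
Moreover, if $-\eps\le t_1\le t_2$ and $(t_2,h)$ is admissible, then
\[
e(t_2,h)-e(t_1,h)\ge(c_*-1)(t_2-t_1).
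\]
\end{theorem}

\section{Proof of main results}\label{sec:main}

For $s\in[-1,1]$ and $y\ge0$, we define
\begin{align*}
P(s,y)&=\frac1{\eps^2k^{1/3}}\Big(p(s\eps,y\eps^{3/2})-p(0,0)-\int_0^{s\eps}e^\rf(t)\,dt\Big),\\
\mu(s,y)&=\frac{m(s\eps,y\eps^{3/2})}{\eps^{1/2}k^{1/3}},\qquad
D(s,y)=\frac{e(s\eps,y\eps^{3/2})-e^\rf(s\eps)}{\eps k^{1/3}}.
\end{align*}
Thus $P(0,0)=0$, $\partial_yP=\mu$ and $\partial_sP=D$. The function $\mu$ is increasing in both variables and concave in $y$. By the Griffiths inequalities, $D\ge0$, also at $y=0$.

Theorems~\ref{thm:star} and \ref{thm:heat} give, for $y>0$,
\begin{align}
D(s,y)&\le\kappa\mu(s,y)^2+o(1),\label{eq:P1}\\
D(s_2,y)&\ge D(s_1,y)-o(1)\qquad(s_1\le s_2).\label{eq:P2}
\end{align}
Here $o(1)\to0$ as $\eps\to0$, uniformly where $y$ and $\mu$ are bounded.

For fixed $y>0$ and small $\eps$, \eqref{eq:in-iso} and concavity give
\begin{equation}\label{eq:P3}
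c_1y^{1/3}\le\mu(0,y)\le c_2y^{1/3},\qquad P(0,y)\ge\tfrac12c_1y^{4/3}.
\end{equation}
Since $D\ge0$, we have $P(-\sigma,0)\le0$ for $\sigma\in(0,1]$. By concavity, $m(t,h)\le\chi(t)h$ for $t<0$. Hence, for fixed $\sigma$ and small $\eps$, \eqref{eq:in-chi} gives
\begin{equation}\label{eq:P4}
P(-\sigma,y)\le c_3y^2/\sigma .
\end{equation}
The constants $c_i$ do not depend on $y$ or $\sigma$.

\begin{proof}[Proof of Theorem~\ref{thm:mag}]
\emph{Upper bound.}
Fix $y_0$ with $y_0^{2/3}>80\kappa c_2$, and let $\mu_0=\mu(0,y_0)$. Suppose that $\mu(s,y_0)=10\mu_0$ for some $s\in[0,1]$. Then $\mu(s',2y_0)\le20\mu_0$ for all $s'\le s$. Since $P(s,y_0)\ge0$, it follows from \eqref{eq:P1} that
\[
10y_0\mu_0\le P(s,2y_0)-P(s,y_0)\le P(0,2y_0)+400\kappa\mu_0^2+o(1)\le5y_0\mu_0+400\kappa\mu_0^2 .
\]
This gives $y_0\le80\kappa\mu_0$, which contradicts \eqref{eq:P3} and the choice of $y_0$. By continuity in $s$,
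\begin{equation}\label{eq:upper}
\mu(s,y)\le c_4:=10c_2y_0^{1/3}\qquad(s\le1,\ y\le y_0).
\end{equation}
In particular, $m_+(\eps)\le c_4\eps^{1/2}k^{1/3}$.

\smallskip\noindent\emph{Lower bound.}
Fix a small $y\in(0,y_0]$, and set $\sigma=4c_3y^{2/3}/c_1\le1$. By \eqref{eq:P3} and \eqref{eq:P4},
\[
P(0,y)-P(-\sigma,y)\ge\tfrac14c_1y^{4/3}.
\]
Therefore $D(s,y)\ge c_5y^{2/3}$ for some $s\in[-\sigma,0]$, where $c_5=c_1^2/(16c_3)$. By \eqref{eq:P2}, the same bound holds up to $o(1)$ for all $s\in[0,1]$. With \eqref{eq:upper}, this gives
\[
P(1,0)\ge P(1,y)-c_4y\ge c_5y^{2/3}-c_4y-o(1).
\]
We choose $y$ small enough that $c_4y\le\frac12c_5y^{2/3}$, and conclude that
\begin{equation}\label{eq:Plower}
P(1,0)\gtrsim1 .
\end{equation}
On the other hand, \eqref{eq:P1} gives $P(1,y')\le P(0,y')+\kappa\mu(1,y')^2+o(1)$, uniformly in $y'\le y_0$. Letting $y'\downarrow0$, we obtain $\mu(1,0+)\gtrsim1$.
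\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:eos}]
The lower bound on $m(t,h)$ follows from monotonicity, Theorem~\ref{thm:mag} and \eqref{eq:in-iso}. The upper bound is \eqref{eq:upper} with $\eps=\max\{t,(h/y_0)^{2/3}\}$.

The upper bound on $m(-t,h)$ follows from $m(-t,h)\le\min\{\chi(-t)h,\,m(0,h)\}$. For the lower bound, \eqref{eq:P1} and \eqref{eq:P3} give
\[
y\mu(-1,y)\ge P(-1,y)\ge\tfrac12c_1y^{4/3}-\kappa c_2^2y^{2/3}-o(1).
\]
Hence $\mu(-1,y_1)\gtrsim1$ for a large constant $y_1$. If $h\le y_1t^{3/2}$, we take $\eps=t$ and use concavity in $h$. Otherwise we take $\eps=(h/y_1)^{2/3}$ and use $m(-t,h)\ge m(-\eps,h)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:energy}]
Take $\eps=t$. By \eqref{eq:P1} and \eqref{eq:upper}, $D(1,0+)\lesssim1$. By \eqref{eq:P2} and \eqref{eq:Plower}, $D(1,0+)\gtrsim1$. For $s\le0$, we have $\mu(s,0+)=0$, so $D(s,0)=o(1)$. Finally, Theorem~\ref{thm:heat} gives
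\[
e^\rf(\pm\eps)-e^\rf(0)=\pm c_*\eps+O(\eps\log k),\qquad0\le c_*\lesssim k^{1/3}.
\]
These facts give both estimates for the energy.

For the susceptibility, fix $y$ with $c_1y^{1/3}\ge2c_4$. Then $\mu(1,y)-\mu(1,0+)\ge c_4$. By concavity, $\chi_+(\eps)\ge(c_4/y)\,k^{1/3}/\eps$.
\end{proof}

\section{Random currents}\label{sec:currents}

\subsection{The Simon--Griffiths approximation}

We replace each site $x$ by a block $[x]$ of $N$ Ising spins, and set
\[
\vp_x=q\sum_{a\in[x]}\sigma_a,\qquad q=(3g)^{-1/4}N^{-3/4}.
\]
Two spins have coupling $q^2$ if they lie in neighbouring blocks, and coupling $N^{-1}-(\nu+8)q^2$ if they lie in the same block. Each spin has coupling $hq$ with a ghost vertex $\gh$. We regard the ghost as an ordinary vertex of a zero-field Ising model.

In finite volume, all moments of $\vp$ converge as $N\to\infty$ to those of the $\vp^4$ model \cite{SG73}. Let $\alpha=(Nq)^{-2}$, and note that $N\alpha\to\infty$. For distinct vertices $a\in[x]$ and $b\in[y]$, the permutation symmetry within blocks gives
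\begin{equation}\label{eq:dict}
\la\sigma_a\sigma_b\ra=\alpha\big(\la\vp_x\vp_y\ra+o(1)\big),\qquad
\la\sigma_a\vp_y\ra=\alpha^{1/2}\la\vp_x\vp_y\ra,\qquad
\la\sigma_a\sigma_\gh\ra=\alpha^{1/2}\la\vp_x\ra .
\end{equation}
We always let $N\to\infty$ first and the volume tend to infinity second, with $\eps$ fixed. Terms that vanish in these limits are omitted.

\subsection{Switching and conditioning}

Let $\sG$ be a finite graph with couplings $J_e\ge0$. Parallel edges are allowed. A \emph{current} $\bn$ assigns a nonnegative integer to each edge. Its weight is $w(\bn)=\prod_eJ_e^{\bn_e}/\bn_e!$, and its sources $\partial\bn$ are the vertices of odd degree. Let $Z_\sG$ be the total weight of sourceless currents. Then $\la\sigma_X\ra_\sG=Z_\sG^{-1}\sum_{\partial\bn=X}w(\bn)$ \cite{Aiz82}.

For a subgraph $\sB$ of $\sG$, we define
\[
W^{X,Y}[F]=\frac1{Z_\sG Z_\sB}\sum_{\substack{\bn_1\text{ on }\sG\\\partial\bn_1=X}}\ \sum_{\substack{\bn_2\text{ on }\sB\\\partial\bn_2=Y}}w(\bn_1)w(\bn_2)F .
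\]
We write $W_\sB$ when both currents are on $\sB$. The relation $a\con b$ means that $a$ and $b$ are joined by edges \emph{of $\sB$} on which $\bn_1+\bn_2>0$. We write $C(a)$ and $C(A)$ for the resulting clusters of a vertex and of a set. An \emph{exit} of a cluster is an edge of $\sG$ that is not in $\sB$, touches the cluster, and has $\bn_1>0$.

The switching lemma \cite[Lemma~2.2]{ADS15} states that, for any function $F$ of $\bn_1+\bn_2$,
\begin{equation}\label{eq:switch}
W^{X,Y}[F;\,a\con b]=W^{X\triangle\{a,b\},\,Y\triangle\{a,b\}}[F;\,a\con b].
\end{equation}
We use three of its consequences:
\begin{align}
W^{ij,\emptyset}[i\ncon j]&=\la\sigma_i\sigma_j\ra_\sG-\la\sigma_i\sigma_j\ra_\sB,\label{eq:diff}\\
W^{jz,\emptyset}[v\in C(j)]&=\la\sigma_j\sigma_v\ra_\sB\la\sigma_v\sigma_z\ra_\sG,\label{eq:first}\\
W_\sB^{ijuv,\emptyset}[i\ncon j]&=\la\sigma_i\sigma_j;\sigma_u\sigma_v\ra_\sB.\label{eq:trunc}
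\end{align}

To \emph{condition on a cluster} $T$ means to fix $T$ and both currents on all edges that touch it. The remaining currents are independent, and live on $\sG\setminus T$ and $\sB\setminus T$. They keep their sources outside $T$. In addition, $\bn_1$ acquires a source at each vertex that receives an odd total current from the exits of $T$.

If $T$ has no exit, the summation over the remaining currents produces the factor $\zeta_\sG(T)\zeta_\sB(T)$ times their correlation functions. Here $\zeta_\sG(T)=Z_{\sG\setminus T}/Z_\sG$. By the Griffiths inequalities,
\begin{equation}\label{eq:zeta}
\zeta_\sG(T)\le\zeta_\sB(T).
\end{equation}

\begin{lemma}[Removing a path]\label{lem:drop}
Let $z$ be a vertex outside $\sB$. Let $E$ be an event determined by $C(A)$. Then
\[
W^{vz,Y}[v\ncon A,\ E,\ C(A)\text{ has no exit}]\le\la\sigma_v\sigma_z\ra_\sG\,W_\sB^{\emptyset,Y}[v\ncon A,\ E].
\]
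\end{lemma}

\begin{proof}
Condition on $T=C(A)$. Then use \eqref{eq:zeta} and $\la\sigma_v\sigma_z\ra_{\sG\setminus T}\le\la\sigma_v\sigma_z\ra_\sG$.
\end{proof}

\begin{lemma}[Two points in a cluster]\label{lem:second}
Write $S_{ab}=\la\sigma_a\sigma_b\ra_\sG$. For distinct vertices $j,u,v$ of $\sB$,
\[
W^{jz,\emptyset}[u,v\in C(j)]\le S_{ju}S_{uv}S_{vz}+S_{jv}S_{vu}S_{uz}+S_{ju}W^{uz,\emptyset}[u\ncon v,\ C(v)\text{ has an exit}].
\]
The last term vanishes if $\sB=\sG$.
\end{lemma}

\begin{proof}
Let $S'_{ab}=\la\sigma_a\sigma_b\ra_\sB\le S_{ab}$. By \eqref{eq:switch}, the left-hand side equals $W^{uz,ju}[u\con v]$.

Condition on $T=C(v)$, and let $\E$ be the expectation under $W^{\emptyset,\emptyset}$. Adding the sources $j,u$ to $\bn_2$ outside $T$ multiplies the conditional weight by a factor that we write as $S'_{ju}X$. Adding the sources $u,z$ to $\bn_1$ outside $T$ multiplies it by $S_{uz}Y$. Each factor is set to zero if one of its sources lies in $T$. By the Griffiths inequalities, $X\le1$, and $Y\le1$ when $T$ has no exit. Therefore
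\[
\frac{W^{uz,ju}[u\con v]}{S'_{ju}S_{uz}}=1-\E[XY]\le\E[1-Y]+\E[1-X]+\E[Y;\,T\text{ has an exit}].
\]
By \eqref{eq:switch},
\[
S_{uz}\E[1-Y]=W^{uz,\emptyset}[u\con v]=S'_{uv}S_{vz},\qquad
S'_{ju}\E[1-X]=W^{\emptyset,ju}[u\con v]\le S'_{jv}S_{vu}.
\]
The remaining expectation gives the last term in the statement.
\end{proof}

\subsection{Reflection in the faces of a box}\label{sec:faces}

In the rest of this section, and in Sections~\ref{sec:thin}--\ref{sec:star}, $(t,h)$ is admissible and $G=G_{t,h}$. The graph $\sG$ is the Ising approximation of the model $(t,h)$ on a torus of large even period.

For a box $B\subset\Lambda_{2R}$, the subgraph $\sB$ consists of the blocks in $B$ and the edges among them. It contains no ghost edge. Let $\Theta(B)$ be the set of reflections in the eight lattice hyperplanes that lie just outside the faces of $B$. These act on blocks, and they fix $\gh$.

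\begin{lemma}[Reflection]\label{lem:reflect}
Let $T$ be a set of vertices of $\sB$, and let $v\in\sB\setminus T$. Consider the currents on $\sG\setminus T$ with sources $\{v\}\triangle X$ in which $v$ is joined to a vertex outside $\sB$. Their total weight, divided by $Z_{\sG\setminus T}$, is at most
\[
\sum_{\theta\in\Theta(B)}\la\sigma_{\theta v}\sigma_X\ra_{\sG\setminus T}+ChR^2\alpha^{1/2}\la\sigma_\gh\sigma_X\ra_{\sG\setminus T}.
\]
In particular, this bounds $\la\sigma_v\sigma_X\ra_{\sG\setminus T}$ when $X$ is disjoint from $\sB$.
\end{lemma}

\begin{proof}
A path from $v$ first leaves $\sB$ either by a ghost edge $\{b,\gh\}$ or by stepping onto one of the eight hyperplanes.

In the first case, we remove one unit of current from $\{b,\gh\}$, add a sourceless current on $\sB\setminus T$, and switch along $v\con b$. This gives the bound $hq\sum_b\la\sigma_v\sigma_b\ra_\sB\la\sigma_\gh\sigma_X\ra_{\sG\setminus T}$. By \eqref{eq:dict} and Lemma~\ref{lem:ref}, $q\sum_b\la\sigma_v\sigma_b\ra_\sB\lesssim\alpha^{1/2}R^2$.

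In the second case, let $\theta$ be the reflection in that hyperplane. Its fixed set splits the torus into two open halves. Call the half that contains $B$ the left half. Let $E$ be the set of edges of $\sG\setminus T$ with an endpoint in the left half. Since $T$ is on the left, the edges of $\theta E$ all belong to $\sG\setminus T$, with the same couplings.

Fix the multigraph $\mathcal M=\bn|_E+\theta(\bn|_{\theta E})$, and fix $\bn$ off $E\cup\theta E$. Summing over the currents with these data amounts to assigning each edge of $\mathcal M$ to the left or the right, with equal weights. In $\mathcal M$, there is a path from $v$ to a fixed vertex of $\theta$. Choose one such path, depending only on $\mathcal M$, and stop it at its first fixed vertex. Exchanging the sides of its edges is a bijection on assignments, and it changes the source set by $\{v,\theta v\}$. So these currents contribute at most $\la\sigma_{\theta v}\sigma_X\ra_{\sG\setminus T}$.
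\end{proof}

From now on, $B=\Lambda_R+\xi$ with $\xi\in\Lambda_{R/2}$. A vertex is \emph{central} if its block lies in $\Lambda_{R^{1/20}}$. An \emph{image vertex} is a vertex $\theta u$ with $u$ central and $\theta\in\Theta(B)$. Image vertices are at distance at least $R/3$ from $B$.

By \eqref{eq:diff}, Lemma~\ref{lem:reflect} and \eqref{eq:Gamma}, $0\le G(x-y)-G_B(x,y)\lesssim\Gamma$ for $x,y\in\Lambda_{R^{1/20}}$. With \eqref{eq:local} and \eqref{eq:in-G}, this shows that
\begin{equation}\label{eq:Gclose}
G(x-y),\ G_B(x,y)=G_c(x-y)\big(1+O(R^{-1/2})\big)\qquad(x,y\in\Lambda_{R^{1/20}}).
\end{equation}

\begin{lemma}[A second long cluster]\label{lem:exit}
Let $a\ne v$ be central vertices, and let $z$ be an image vertex. Let $Y$ be a set of $0$, $2$ or $4$ central vertices. Then
\[
W^{vz,Y}[a\ncon v,\ C(a)\text{ has an exit}]\lesssim R\,\Gamma^2\,\alpha^{(|Y\triangle\{a\}|+3)/2}.
\]
\end{lemma}

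\begin{proof}
Let $\{b,b'\}$ be an exit, with $b\in C(a)$. We remove one unit of $\bn_1$ from it, and switch along $a\con b$. The left-hand side is then at most
\[
\sum_{b,b'}J_{bb'}\,\la\sigma_Y\sigma_a\sigma_b\ra_\sB\,V(b').
\]
Here $V(b')$ is the normalised weight of currents on $\sG$ with sources $v,z,a,b'$ in which $v$ is not joined to $a$ inside $\sB$.

In such a current, $v$ is joined to a vertex outside $\sB$. We apply Lemma~\ref{lem:reflect} with $T=\emptyset$ and with the smaller box $\Lambda_{R/10}$. The reflected copy of $v$ and the vertices $z$, $a$, $b'$ are at mutual distances of order $R$ when $b'\ne\gh$. The same holds for the first three of them when $b'=\gh$. The Gaussian inequality and \eqref{eq:Gamma} therefore give
\[
V(b')\lesssim\alpha^2\Gamma^2\quad(b'\ne\gh),\qquad V(\gh)\lesssim\alpha^{3/2}\Gamma^{3/2}.
\]
By the Gaussian inequality and Lemma~\ref{lem:ref}, for $y\in B$,
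\[
q\sum_{b\in[y]}\la\sigma_Y\sigma_a\sigma_b\ra_\sB\lesssim\alpha^{|Y\triangle\{a\}|/2}\sum_x\|y-x\|^{-2},
\]
where $x$ runs over the blocks of the vertices in $Y\triangle\{a\}$.

There are $O(R^3)$ lattice edges that leave $B$, and the sum over $b'$ in a block gives a factor $Nq=\alpha^{-1/2}$. These edges thus contribute $O(R^3R^{-2}\Gamma^2)$ times the stated power of $\alpha$. The ghost edges contribute $O(hR^2\Gamma^{3/2})=O(\Gamma^2)$ times the same power.
\end{proof}

\section{The specific heat: proof of Theorem~\ref{thm:heat}}\label{sec:heat}

In this section, the volume is a large box with free boundary conditions. A superscript $\tau$ denotes the zero-field model with parameter $-\tau$. A prime denotes a model with field $h\ge0$ and site-dependent parameters $t_y\in[-\tau,\tau]$. Let $S=\{y:t_y\ne-\tau\}$.

\begin{lemma}\label{lem:compare}
For $x\ne0$,
\begin{equation}\label{eq:L}
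\la\vp_0^2;\vp_x^2\ra^\tau-\la\vp_0^2;\vp_x^2\ra'\lesssim G^\tau(0,x)\Big[\tau\sum_{y\in S}G'(0,y)G^\tau(y,x)+h\la\vp_0\ra'\sum_yG^\tau(y,x)\Big].
\end{equation}
If $h=0$, then also
\begin{equation}\label{eq:U}
\la\vp_0^2;\vp_x^2\ra'-\la\vp_0^2;\vp_x^2\ra^\tau\lesssim\tau\,G'(0,x)\sum_{y\in S}G'(0,y)G'(y,x).
\end{equation}
\end{lemma}

\begin{proof}
Here $\sB$ is the graph of the model $\tau$, and $\sG$ is the graph of the primed model. We obtain $\sG$ from $\sB$ by adding \emph{extra edges}. These are the ghost edges, and parallel edges of coupling $(t_y+\tau)q^2$ inside the blocks $[y]$, $y\in S$.

Take distinct $i,j\in[0]$ and distinct $u,v\in[x]$. On either graph,
\[
\la\vp_0^2;\vp_x^2\ra=\big(N(N-1)q^2\big)^2\la\sigma_i\sigma_j;\sigma_u\sigma_v\ra .
\]
By \eqref{eq:trunc} and symmetry, the last factor is twice the weight of the event $\{i\con u,\ i\ncon j\}$ for two currents on that graph.

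For \eqref{eq:L}, let $\omega(T)$ be the weight of pairs of currents on the edges of $\sB$ inside $T$ that connect $T$ and have sources $\{i,u\}$ and $\emptyset$. Conditioning on $T=C(i)$ gives
\begin{align*}
\tfrac12\la\sigma_i\sigma_j;\sigma_u\sigma_v\ra_\sB&=\sum_T\omega(T)\zeta_\sB(T)^2\la\sigma_j\sigma_v\ra_{\sB\setminus T},\\
\tfrac12\la\sigma_i\sigma_j;\sigma_u\sigma_v\ra_\sG&\ge\sum_T\omega(T)\zeta_\sG(T)^2\la\sigma_j\sigma_v\ra_{\sB\setminus T}.
\end{align*}
The sums are over $T$ that contain $i,u$ and not $j,v$. By \eqref{eq:zeta}, $\zeta_\sB^2-\zeta_\sG^2\le2\zeta_\sB(\zeta_\sB-\zeta_\sG)$. The difference of the right-hand sides is therefore at most
\[
2\la\sigma_j\sigma_v\ra_\sB\,W^{\emptyset,iu}[C(i)\text{ has an exit}].
\]
We remove one unit from an exit $\{b,b'\}$ with $b\in C(i)$, and switch along $i\con b$. This bounds the last factor by $\sum_{b,b'}J_{bb'}\la\sigma_u\sigma_b\ra_\sB\la\sigma_i\sigma_{b'}\ra_\sG$. With \eqref{eq:dict}, we obtain \eqref{eq:L}.

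For \eqref{eq:U}, both currents are on $\sG$. By \eqref{eq:zeta}, the configurations in which neither $C(i)$ nor $C(j)$ uses an extra edge have weight at most $\la\sigma_i\sigma_j;\sigma_u\sigma_v\ra_\sB$.

Suppose instead that $C(i)\ni u$ uses an extra edge $\{b,b'\}$. The other cases are symmetric. Conditioning on $C(i)$ bounds the contribution of the sources $j,v$ by $\la\sigma_j\sigma_v\ra_\sG$. We then remove one unit from $\{b,b'\}$, in $\bn_1$ or in $\bn_2$. After this, $i$ is still connected to $b$ or to $b'$. Switching along that connection bounds the remaining weight by
\[
2J_{bb'}\big(\la\sigma_i\sigma_b\ra_\sG\la\sigma_{b'}\sigma_u\ra_\sG+\la\sigma_i\sigma_{b'}\ra_\sG\la\sigma_b\sigma_u\ra_\sG\big).
\]
Summation over the extra edges gives \eqref{eq:U}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:heat}]
Let $r_0=R/k^2$, and define
\[
c_*=\tfrac14\sum_{0<|x|\le r_0}\la\vp_0^2;\vp_x^2\ra_{-\tau,0}.
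\]
By \eqref{eq:in-chi}, $\chi(-\tau)\lesssim k^{1/3}R^2$.

First we apply \eqref{eq:L} with the primed model equal to an admissible $(t,h)$. By \eqref{eq:IR} and \eqref{eq:Gamma}, the bracket in \eqref{eq:L} is at most a multiple of
\[
\tau\big(k+\Gamma\chi(-\tau)\big)+hm\chi(-\tau)\lesssim k^3R^{-2}.
\]
After summation over $|x|\le r_0$, the error is $O(k^3r_0^2R^{-2})=O(k^{-1})$. In finite volume, $\partial_te=\frac14\sum_x\la\vp_0^2;\vp_x^2\ra$, and all terms are nonnegative. Integration in $t$ gives the last assertion of the theorem.

The same estimate applies at $(t,h)=(0,0)$. With \eqref{eq:in-ee}, it gives $c_*\lesssim k^{1/3}$.

Finally,
\[
\partial_te^\rf=\tfrac14\sum_{x\in\Lambda_{2R}}\la\vp_0^2;\vp_x^2\ra^\rf .
\]
By \eqref{eq:gauss} and Lemma~\ref{lem:ref}, the terms with $x=0$ or $|x|>r_0$ sum to $O(\log k)$. For the other terms, we apply \eqref{eq:L} and \eqref{eq:U} with $S\subset\Lambda_{2R}$. They show that these terms sum to $c_*+O(\tau kr_0^2)=c_*+o(1)$.
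\end{proof}

\section{Long clusters are not thin}\label{sec:thin}

We return to the graphs $\sG$ and $\sB$ of Section~\ref{sec:faces}. The box $B=\Lambda_R+\xi$ is now random, with $\xi$ uniform on $\Lambda_{R/2}$. We write $\E_B$ for the average over $\xi$.

\subsection{Windows}

Let $Q_r=r\mathbf e_1+\Lambda_{r/8}$. The \emph{window} of length $L$ based at the radius $r=4^{s_0}$ is the function
\[
a(x)=\frac1L\sum_{s=s_0}^{s_0+L-1}\frac{\mathbf 1[x\in Q_{4^s}]}{\sum_{y\in Q_{4^s}}G_c(y)}.
\]
It satisfies
\begin{equation}\label{eq:window}
\sum_xa(x)G_c(x)=1,\qquad2\sum_{x,y}a(x)a(y)G_c(x)G_c(x-y)\le1+\frac CL .
\end{equation}
To verify the inequality, let $x\in Q_{4^s}$ and $y\in Q_{4^{s'}}$. If $s<s'$, then $G_c(x-y)\le G_c(y)(1+C4^{s-s'})$ by \eqref{eq:in-G} and \eqref{eq:grad}. These pairs contribute at most $1+C/L$. By \eqref{eq:in-G}, each pair $s\ge s'$ contributes $O(16^{s'-s}L^{-2})$.

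For a cluster $C$ and a function $a\ge0$, we define
\[
U_a(C)=\frac1{N\alpha}\sum_xa(x)\,\big|C\cap[x]\big| .
\]
With this normalisation, the powers of $\alpha$ cancel in \eqref{eq:first} and in Lemma~\ref{lem:second}. In the second moment of $U_a$, the terms with two equal vertices vanish as $N\to\infty$.

We use the following windows.
\begin{itemize}
\item Let $K=\lceil\log_2k\rceil$. The windows $a_1,\dots,a_K$ have a constant length $L$, chosen below. The first is based at a radius of order $R^{1/200}$. The base radius of $a_{n+1}$ is $4^{L+\lceil\sqrt k\rceil}$ times that of $a_n$. For small $\eps$, all of them are supported in $\Lambda_{R^{1/100}}$.
\item The window $a_*$ is based at a radius of order $R^{1/40}$. It has length of order $k$, and is supported in $\Lambda_{R^{1/20}}$.
\end{itemize}
We write $U_n$ and $U_*$ for the corresponding functionals. A cluster is \emph{thin} if $U_n<\frac14$ for at least $K/3$ of the indices $n$.

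\begin{proposition}\label{prop:thin}
The constant $L$ can be chosen so that the following holds for small $\eps$. Let $j\in[0]$. Let $z$ be the image of a vertex of $[0]$ under the reflection in a given face of $B$. Then
\[
\E_B\,\alpha^{-1}W^{jz,\emptyset}[C(j)\text{ is thin}]\lesssim\Gamma/k .
\]
\end{proposition}

The proof has two steps. The first treats a cluster whose second source is nearby and spread out, so that we can use translation invariance. The second moves the distant source $z$ to such a position.

\subsection{A nearby source}

Let $M>0$. For $I\subset\{1,\dots,K\}$, define
\[
\lambda_I=M\sum_{n\in I}a_n,\qquad F_I=\exp(-U_{\lambda_I}).
\]
Let $A$ be a random set that contains each vertex of $[x]$ independently with probability $1-e^{-\lambda_I(x)/(N\alpha)}$. Then $F_I(C)$ is the probability that $A$ misses $C$.

For sites $x\ne y$, let $\pi^{x,y}$ be the measure $\alpha^{-1}W_\sB^{uv,\emptyset}$ on the cluster $C(u)$, where $u\in[x]$ and $v\in[y]$. Its mass is $G_B(x,y)$. We define
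\[
\pi^x=\E_B\sum_ya_*(y)\pi^{x,y},\qquad\Xi_I(x)=\pi^x[F_I].
\]

\begin{lemma}\label{lem:laplace}
There is a constant $C$, independent of $M$ and $L$, such that for small $\eps$,
\[
\Xi_I(0)\le2\big(e^{-M/2}+C/L\big)^{|I|}+e^{-\sqrt k},
\]
provided that $e^{-M/2}+C/L\le1$.
\end{lemma}

\begin{proof}
Let $n=\min I$ and $I'=I\setminus\{n\}$. Write $U=U_n$, $F=F_{I'}$ and $\Xi=\Xi_{I'}$. Let $r$ be the outer radius of $a_n$. The windows of $I'$ and $a_*$ begin at a radius $r'$ with $r/r'\lesssim4^{-\sqrt k}$. In this proof, $\delta$ denotes any quantity that is $O(MK4^{-\sqrt k})$.

\smallskip\noindent\emph{Translation.}
We claim that $\Xi(x)=\Xi(0)+\delta$ for $|x|\le r$. Translating $x$ to the origin shifts $B$, $a_*$ and $\lambda_{I'}$ by $x$.
\begin{itemize}
\item The law of $B$ changes by $O(r/R)$ in total variation.
\item The change of $a_*$ costs at most $\sum_y|a_*(y+x)-a_*(y)|\,G_B(0,y)\lesssim r/r'$.
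\item By \eqref{eq:first}, the change of $\lambda_{I'}$ costs at most
\[
\sum_{w,y}|\lambda_{I'}(w+x)-\lambda_{I'}(w)|\,a_*(y)G_B(0,w)G_B(w,y)\lesssim MKr/r'.
\]
\end{itemize}
This proves the claim.

\smallskip\noindent\emph{Moments.}
We represent $F$ by the random set $A$, and condition on $T=C(A)$. Let $G_T$ be the two-point function of $\sB\setminus T$, normalised by $\alpha^{-1}$. It is zero if one of its arguments lies in $T$. Let $\E$ be the average over $A$, over $B$, and over two sourceless currents on $\sB$. Then
\[
\Xi(x)=\sum_ya_*(y)\E\,G_T(x,y),\qquad
\pi^0[UF]=\sum_{x,y}a_n(x)a_*(y)\E\big[G_T(0,x)G_T(x,y)\big].
\]
The second identity is \eqref{eq:first} on the graph $\sB\setminus T$. By \eqref{eq:first} again,
\[
\E\big[G_B(0,x)-G_T(0,x)\big]\le\E_B\sum_w\lambda_{I'}(w)G_B(0,w)G_B(w,x)\lesssim MK(r')^{-2}.
\]
Since $G_T\le G_B$ and $\sum_xa_n(x)\lesssim r^2$, replacing $G_T(0,x)$ by $G_B(0,x)$ in $\pi^0[UF]$ costs $\delta$. With \eqref{eq:Gclose}, \eqref{eq:window} and the claim, we obtain
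\[
\pi^0[UF]=\Xi(0)+\delta .
\]
Next we apply Lemma~\ref{lem:second} with both graphs equal to $\sB\setminus T$. We bound the first two factors of each product by $G_B$, and obtain
\[
\pi^0[U^2F]\le2\sum_{x,x'}a_n(x)a_n(x')G_c(x)G_c(x-x')\,\Xi(x')+\delta\le(1+C/L)\,\Xi(0)+\delta .
\]
Therefore $\pi^0[(U-1)^2F]\le(C/L)\,\Xi(0)+\delta$.

\smallskip\noindent\emph{Iteration.}
Since $e^{-MU}\le e^{-M/2}+4(U-1)^2$, we have, with a new $C$,
\[
\Xi_I(0)\le\big(e^{-M/2}+C/L\big)\Xi_{I'}(0)+\delta .
\]
We iterate this at most $K$ times, and use $\Xi_\emptyset(0)\le2$ and $K|\delta|\le e^{-\sqrt k}$.
\end{proof}

We now fix $M$, and then $L$, so that
\begin{equation}\label{eq:ML}
e^{M/4}\big(e^{-M/2}+C/L\big)\le2^{-6}.
\end{equation}

\subsection{Proof of Proposition~\ref{prop:thin}}

Let $\rho$ be the measure $\alpha^{-1}W^{jz,\emptyset}$ on the cluster $C(j)$. We also write $z$ for the site of the image vertex. The mass of $\rho$ is $G(z)\lesssim\Gamma$.

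Let $K'=\lceil K/3\rceil$. A thin cluster has $F_I\ge e^{-MK'/4}$ for some $I$ with $|I|=K'$. Hence
\begin{equation}\label{eq:thinsplit}
\mathbf 1[\text{thin}]\le4(U_*-1)^2+2e^{MK'/4}\sum_{|I|=K'}U_*F_I .
\end{equation}

We begin with the first term. By \eqref{eq:grad}, $G(z-y)=G(z)+O(\Gamma R^{-1/2})$ for $y$ in the support of $a_*$. Also, $\sum_ya_*(y)\lesssim R^{1/10}$. By \eqref{eq:first} and \eqref{eq:Gclose},
\[
\rho[U_*]=G(z)+O(\Gamma R^{-1/2}).
\]
Lemma~\ref{lem:second}, Lemma~\ref{lem:exit} with $Y=\emptyset$, and \eqref{eq:window} give
\[
\rho[U_*^2]\le(1+C/k)G(z)+O(\Gamma R^{-1/2})+O(R^{1/5}R\,\Gamma^2).
\]
Since $R\Gamma\le2k^2/R$, it follows that $\rho[(U_*-1)^2]\lesssim\Gamma/k$.

For the second term of \eqref{eq:thinsplit}, we represent $F_I$ by the random set $A$. By \eqref{eq:switch},
\[
W^{jz,\emptyset}[v\in C(j),\ j\ncon A]=W^{vz,jv}[v\ncon A].
\]
If $C(A)$ has no exit, we use Lemma~\ref{lem:drop}. Otherwise we use Lemma~\ref{lem:exit} for each vertex of $A$. The expected size of $A$ is at most $\alpha^{-1}\sum_x\lambda_I(x)\lesssim\alpha^{-1}R^{1/10}$. After summation over $v$, this gives
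\[
\E_B\,\rho[U_*F_I]\lesssim\Gamma\,\Xi_I(0)+R^{1/5}R\,\Gamma^2 .
\]
There are at most $2^K$ sets $I$, and $2^Ke^{MK'/4}=k^{O(1)}$. By Lemma~\ref{lem:laplace} and \eqref{eq:ML}, the second term of \eqref{eq:thinsplit} therefore contributes at most a multiple of
\[
\Gamma\Big(2^{K-6K'}+k^{O(1)}\big(e^{-\sqrt k}+R^{-1/2}\big)\Big)\lesssim\Gamma/k .
\]
This completes the proof. \qed

\section{The energy bound: proof of Theorem~\ref{thm:star}}\label{sec:star}

The lower bound follows from the Griffiths inequalities. So does the inequality $e^\rf(t)\ge\frac12\la\vp_0^2\ra_B$, for every $B\subset\Lambda_{2R}$. Fix distinct vertices $i,j\in[0]$. Since $\la\vp_0^2\ra=Nq^2+N(N-1)q^2\la\sigma_i\sigma_j\ra$, \eqref{eq:diff} gives
\begin{equation}\label{eq:start}
e(t,h)-e^\rf(t)\le\E_B\,\alpha^{-1}W^{ij,\emptyset}[i\ncon j].
\end{equation}
If neither $C(i)$ nor $C(j)$ is thin, then at least $K/3$ indices $n$ have $U_n\ge\frac14$ for both clusters. By the symmetry between $i$ and $j$,
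\begin{align}
W^{ij,\emptyset}[i\ncon j]\le{}&2\,W^{ij,\emptyset}[i\ncon j,\ C(j)\text{ is thin}]\nonumber\\
&+\frac{48}K\sum_{n=1}^KW^{ij,\emptyset}\big[U_n(C(i))\,U_n(C(j));\ i\ncon j\big].\label{eq:split}
\end{align}

\subsection{Thin clusters}

In the first term of \eqref{eq:split}, we condition on $T=C(j)$. The remaining part of $\bn_1$ has sources $\{i\}\cup X$, with $X$ disjoint from $\sB$. Lemma~\ref{lem:reflect} replaces the source $i$ by one of its images or by the ghost. We then sum over $T$ again, and obtain
\[
W^{ij,\emptyset}[i\ncon j,\ C(j)\text{ is thin}]\le\sum_{\theta\in\Theta(B)}W^{j\,\theta i,\emptyset}[C(j)\text{ is thin}]+C\alpha\,hmR^2 .
\]
By Proposition~\ref{prop:thin}, the contribution of this term to \eqref{eq:start} is
\begin{equation}\label{eq:thinpart}
O\big(\Gamma/k+hmR^2\big).
\end{equation}

\subsection{Moving both sources}

Fix $n$. Let $v\in[x]$ and $u\in[y]$ be distinct vertices, with $x$ and $y$ in the support of $a_n$. Two applications of \eqref{eq:switch} give
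\[
w_{vu}:=W^{ij,\emptyset}[i\con v,\ j\con u,\ i\ncon j]=W^{vu,\,ijvu}[i\con v,\ j\con u,\ i\ncon j].
\]

We condition on $T=C(i)$. Outside $T$, the current $\bn_2$ has sources $j,u$, so the connection $j\con u$ is automatic. The current $\bn_1$ has sources $\{u\}\cup X$, with $X$ disjoint from $\sB$. We apply Lemma~\ref{lem:reflect} to the source $u$. In the ghost term, we bound the contribution of the sources $j,u$ by $\la\sigma_j\sigma_u\ra_\sB$. The result is
\[
w_{vu}\le\sum_{\theta\in\Theta(B)}W^{v\,\theta u,\ ijvu}[j\con u,\ j\ncon i,\ j\ncon v]+C\alpha^3hmR^2\,G_B(0,x)G_B(0,y).
\]

In each term of the sum, we distinguish two cases. If $C(j)$ has no exit, we use Lemma~\ref{lem:drop} with $A=\{j\}$, followed by \eqref{eq:trunc}. If $C(j)$ has an exit, we use Lemma~\ref{lem:exit} with $a=j$. Since $\la\sigma_v\sigma_{\theta u}\ra_\sG\lesssim\alpha\Gamma$,
\[
w_{vu}\lesssim\alpha\Gamma\la\sigma_i\sigma_j;\sigma_v\sigma_u\ra_\sB+\alpha^3R\,\Gamma^2+\alpha^3hmR^2\,G_B(0,x)G_B(0,y).
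\]
We multiply by $\alpha^{-1}(N\alpha)^{-2}a_n(x)a_n(y)$ and sum over $v$ and $u$. We also use \eqref{eq:local} and $\sum_xa_n(x)\lesssim R^{1/50}$. This gives
\begin{align}
&\alpha^{-1}W^{ij,\emptyset}\big[U_n(C(i))\,U_n(C(j));\ i\ncon j\big]\nonumber\\
&\qquad\lesssim\Gamma\sum_{x,y}a_n(x)a_n(y)\la\vp_0^2;\vp_x\vp_y\ra_{0,0}+\Gamma R^{-1/2}+hmR^2 .\label{eq:near}
\end{align}
The remaining correlation function belongs to the critical model.

\subsection{The critical estimate}

Let $r$ be the base radius of $a_n$, and let $\theta$ be the reflection in the hyperplane $\{x_1=r/2\}$. The support of $a_n$ lies in $\{x_1\ge7r/8\}$. By reflection positivity, \eqref{eq:in-ee}, \eqref{eq:gauss} and \eqref{eq:in-G},
\[
\la\vp_0^2;\vp_x\vp_y\ra_{0,0}\le\la\vp_0^2;\vp_{r\mathbf e_1}^2\ra_{0,0}^{1/2}\,\la\vp_x\vp_y;\vp_{\theta x}\vp_{\theta y}\ra_{0,0}^{1/2}\lesssim(\log r)^{-1/3}r^{-4}.
\]
Since $L$ is a constant, $\sum_xa_n(x)\lesssim r^2$. Also, $\log r\asymp k$. The sum in \eqref{eq:near} is therefore $O(k^{-1/3})$, uniformly in $n$.

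Together with \eqref{eq:start}--\eqref{eq:thinpart}, this gives
\[
e(t,h)-e^\rf(t)\lesssim k^{-1/3}\Gamma+hmR^2 .
\]
This proves Theorem~\ref{thm:star}, and completes the proof of Theorems~\ref{thm:mag}--\ref{thm:energy}. \qed

\end{document}
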